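\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nn}{\mathfrak{n}}
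\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ran}{\operatorname{ran}}

\title{The Spin Benjamin-Ono Equation in the Small-Dispersion Limit:\\
Non-Abelian Dispersive Shock Waves for General Smooth Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the pointwise small-dispersion asymptotics of the spin
Benjamin-Ono equation on $\R$ for every smooth Hermitian $n\times n$ initial
datum, at all positive times and away from a caustic set of measure zero. No
analyticity is assumed, and the eigenvalues of the datum may cross or
coincide. On the scale of the wavelength the solution is an exact multi-phase
wave. Its amplitudes are given by a matrix Wiener-Hopf problem, and its
``phase'' is a block triangular isometry. When the eigenvalues are simple, the
isometry is explicit and the error is of first order in the dispersion
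coefficient. As an application we identify the weak limit, and we prove that
it is a strong limit exactly up to the first time at which an eigenvalue of
the datum breaks under the inviscid Burgers flow.
\end{abstract}

\noindent\textbf{Key words.} spin Benjamin-Ono equation, small-dispersion
limit, multi-phase waves, Wiener-Hopf problem

\noindent\textbf{AMS subject classifications.} 35C20, 35Q51, 37K10, 47B35

\section{Introduction}
The spin Benjamin-Ono equation
\begin{equation}\label{eq:sBO}
\partial_tU+\partial_x(U^2)+\ii[U,|D|U]=\eps\,\partial_x|D|U,
\qquad U(0,x)=U_0(x),\qquad x\in\R,
\end{equation}
governs a field $U=U^\eps(t,x)$ of Hermitian $n\times n$ matrices. Here
$D=-\ii\partial_x$, and $\eps>0$ is the dispersion coefficient. The equation
was introduced by Berntson, Langmann, and Lenells \cite{BLL} in connection
with the spin Calogero-Moser system. We use the sign convention of G\'erard
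\cite{GerardSpin}, who found a Lax pair and proved global well-posedness in
$H^k$ for all integers $k\ge2$. The coefficient $\eps$ comes from observing
the equation of those papers on space and time scales of order $1/\eps$. For
$n=1$, \eqref{eq:sBO} is the Benjamin-Ono equation. For $n\ge2$ the commutator
survives at $\eps=0$, and for fields with $U^2=I$ the equation at $\eps=0$ is
the half-wave maps equation \cite{GerardLenzmann}. Thus even the formal
dispersionless limit is nonlocal.

When $\eps$ is small, a steepening front is resolved by oscillations of
wavelength $O(\eps)$. For the Korteweg-de Vries equation their average was
computed by Lax and Levermore \cite{LL} and their profile by Deift, Venakides,
and Zhou \cite{DVZ}. For the scalar Benjamin-Ono equation, multi-phase waves
and their formal modulation theory are due to Dobrokhotov and Krichever
\cite{DK}. The weak limit was found by Miller and Xu \cite{MX}, and G\'erard
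\cite{GerardZero} established it for general data by means of his explicit
formula \cite{GerardExplicit}; see \cite{GerardHe} for the higher flows.
Blackstone, Gassot, G\'erard, and Miller reduced that formula to contour
integrals for rational data \cite{BGGM1}. They then obtained the oscillatory
profile for such data, with error $O(\eps)$ \cite{BGGM2}, and pointed out that
non-rational data cannot be reached by approximation. A recent survey is
\cite{GGM}. Much less is known for integrable equations with several coupled
fields (see \cite[Section 6.4]{Miller}), and we know of no description of the
oscillations for \eqref{eq:sBO} with $n\ge2$.

This paper provides one, for every $n$ and every Hermitian
\[
U_0\in H^\infty:=\bigcap_{k\ge0}H^k(\R).
\]
Two things distinguish the matrix problem from the scalar one. The underlying
differential equation has no integrating factor, even for rational data, so
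there are no contour integrals to analyze. Also, the characteristics through a
point need not pair off into phases, because waves can be exchanged between
eigenvalues of $U_0$.

We now state our results. Put $\widehat f(\xi)=\int\ee^{-\ii\xi y}f(y)\,\dd y$.
Let $L^2_\pm$ and $H^k_\pm$ be the subspaces with Fourier support in
$\pm\xi\ge0$, and let $\Pi$ and $\Pi^\perp$ be the projections onto $L^2_+$ and
$L^2_-$. For $t>0$ and $x\in\R$ define
\begin{equation}\label{eq:m}
\lambda(y):=\frac{x-y}{2t},\qquad m(y):=U_0(y)-\lambda(y)I .
\end{equation}
The matrix $m(y)$ is singular exactly when the Burgers characteristic issuing
from $y$ with one of the eigenvalues of $U_0(y)$ passes through $(t,x)$.

\begin{definition}[Regular points]
The point $(t,x)$ is \emph{regular} if, for each $y\in\R$, the Hermitian form
of $m'(y)$ is nondegenerate on $\ker m(y)$.
\end{definition}

For each $t>0$, almost every $x$ is regular, and at a regular point $\det m$
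has finitely many zeros $y_1<\dots<y_J$ (Lemma~\ref{lem:local}). We use the
following notation.
\begin{itemize}
\item $P_j$ is the orthogonal projection onto $\ker m(y_j)$, and $E_j$ is the
one onto the span of the eigenvectors of $m(y_j)$ with positive eigenvalue.
\item $\Gamma_j:=P_jm'(y_j)P_j$ acts on $\ker m(y_j)$. Its positive and
negative spectral projections are $P_j^\up$ and $P_j^\dn$.
\item $\cN^\up:=\bigoplus_j\ran P^\up_j$ and $\cN^\dn:=\bigoplus_j\ran P_j^\dn$
are external orthogonal sums. If $N:=\dim\cN^\dn$, then $\dim\cN^\up=N+n$.
\item $\bA$ and $\bB$ act on $\cN^\up$ and $\cN^\dn$, respectively, by
multiplying the $j$th component by $\lambda_j:=\lambda(y_j)$.
\end{itemize}

\begin{definition}[The Wiener-Hopf problem]\label{def:K}
Let $\cK$ be the space of $\C^n$-valued functions $\varphi=w+g$, with
$w\in\C^n$ and $g\in H^\infty_-$, such that
\[
m(y)^{-1}\varphi(y)-\sum_{j=1}^J\frac{\Gamma_j^{-1}P_j\varphi(y_j)}{y-y_j}
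\in L^2_+ .
\]
For any continuous $\varphi$, let $a^\up(\varphi)\in\cN^\up$ and
$a^\dn(\varphi)\in\cN^\dn$ have components
$a_j^{\up}=|\Gamma_j|^{-1/2}P_j^{\up}\varphi(y_j)$ and
$a_j^{\dn}=|\Gamma_j|^{-1/2}P_j^{\dn}\varphi(y_j)$.
\end{definition}

\begin{definition}[Causal maps]
A linear map $\Sigma:\cN^\dn\to\cN^\up$ is \emph{causal} if its blocks
$\Sigma_{jk}:\ran P_k^\dn\to\ran P_j^\up$ vanish unless $j<k$. For such a map
we write
\[
\Sigma_{\tau,\zeta}:=\ee^{\ii(\zeta\bA-\tau\bA^2)}\,\Sigma\,
\ee^{-\ii(\zeta\bB-\tau\bB^2)} .
\]
\end{definition}

\begin{proposition}[The wave profile]\label{prop:profile}
Let $(t,x)$ be regular.
\begin{enumerate}
\item[(a)] The map $a^\up:\cK\to\cN^\up$ is an isomorphism. Define
$\bC:\cN^\up\to\cN^\dn$ and $\bR:\cN^\up\to\C^n$ by $\bC a^\up=a^\dn$ and
$\bR a^\up=\sqrt{2t}\,w$ on $\cK$. Then $\bV:=\binom{\bC}{\bR}$ is unitary and
\begin{equation}\label{eq:arrow}
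\bV\bA\bV^*=\begin{pmatrix}\bB&\bQ\\ \bQ^*&\overline U\end{pmatrix},
\qquad \bQ:=\bC\bA\bR^*,\qquad \overline U:=\bR\bA\bR^* .
\end{equation}
\item[(b)] For every causal contraction $\Sigma$, the operator $I-\bC\Sigma$
is invertible. We may therefore define
\begin{equation}\label{eq:W}
W(\Sigma):=\overline U+\Omega(\Sigma)+\Omega(\Sigma)^*,\qquad
\Omega(\Sigma):=\bR\Sigma(I-\bC\Sigma)^{-1}\bQ .
\end{equation}
\item[(c)] If $\Sigma$ is a causal isometry, then
$(\tau,\zeta)\mapsto W(\Sigma_{\tau,\zeta})$ is a smooth quasi-periodic
solution of \eqref{eq:sBO} with dispersion coefficient $1$.
\end{enumerate}
\end{proposition}

The notation $\overline U$ indicates an average, not a complex conjugate.
Nothing defined so far depends on $\eps$. The dispersion enters only through
one causal map. Let $\Phi(y)$ be a unitary fundamental solution of
$\ii\eps\Phi'+m\Phi=0$, put $T_j:=\Phi(y_j)\Phi(y_{j+1})^*$, and define
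\begin{equation}\label{eq:Sigma}
\Sigma^\eps_{jk}:=-\ii\,P_j^\up\,T_jE_{j+1}T_{j+1}\cdots E_{k-1}T_{k-1}\,P_k^\dn,
\qquad j<k .
\end{equation}

\begin{theorem}[Strong small-dispersion asymptotics]\label{thm:main}
Let $n\ge1$, let $U_0\in H^\infty$ be Hermitian, and let $(t,x)$ be regular.
\begin{enumerate}
\item[(i)] The map $\Sigma^\eps$ is a causal contraction, and
$(\Sigma^\eps)^*\Sigma^\eps\to I$ as $\eps\to0$. Uniformly for $(\tau,\zeta)$
in bounded sets,
\begin{equation}\label{eq:main}
U^\eps(t+\eps\tau,x+\eps\zeta)=W(\Sigma^\eps_{\tau,\zeta})+o(1).
\end{equation}
\item[(ii)] Suppose in addition that the eigenvalues $\mu_l(y)$ of $U_0(y)$ are
simple for $y_1\le y\le y_J$. Choose smooth unit eigenvectors $e_l$ with
$e_l^*e_l'=0$. Whenever $y_j<y_k$ are consecutive zeros of $\mu_l-\lambda$
between which it is positive, set
\begin{equation}\label{eq:Sigma-simple}
\widetilde\Sigma^\eps_{jk}:=-\ii\exp\Big(-\frac\ii\eps\int_{y_j}^{y_k}
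(\mu_l-\lambda)\,\dd y\Big)\,e_l(y_j)e_l(y_k)^*,
\end{equation}
and let all other blocks be zero. Then $\widetilde\Sigma^\eps$ is a causal
isometry, and
\[
U^\eps=W(\widetilde\Sigma^\eps)+O(\eps)
\]
uniformly in a neighborhood of $(t,x)$, where all quantities are computed at
the variable point.
\end{enumerate}
\end{theorem}

For the next statement, let $\mu_1\le\dots\le\mu_n$ be the ordered eigenvalues
of $U_0$, which are Lipschitz functions. Write $\|U\|^2=\int\tr U^2\,\dd x$.

\begin{corollary}[Weak limit and breaking time]\label{cor:weak}
For every $t>0$, $U^\eps(t,\cdot)$ converges weakly in $L^2(\R)$ to
$\overline U(t,\cdot)$, and
\begin{equation}\label{eq:defect}
\|U_0\|^2-\|\overline U(t,\cdot)\|^2=2\int_\R\tr(\bQ^*\bQ)\,\dd x .
\end{equation}
The convergence is strong if and only if $1+2t\mu_l'\ge0$ almost everywhere
for every $l$.
\end{corollary}

\begin{remark}[Before breaking]
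If $N=0$, then $\bR$ is unitary and $W=\overline U$. The eigenvalues of the
limit are thus transported by the Burgers equation
$\partial_t\lambda+2\lambda\partial_x\lambda=0$. Its eigenvectors are determined
by the nonlocal problem of Definition~\ref{def:K}. For any $N$,
\eqref{eq:arrow} gives $\tr\overline U=\tr\bA-\tr\bB$, which for $n=1$ is the
alternating sum of \cite{MX,GerardZero}.
\end{remark}

\begin{remark}[The scalar case]
For $n=1$ the hypothesis of (ii) is empty, so the $O(\eps)$ description that
\cite{BGGM2} gives for rational data holds for all data in $H^\infty$. For
example, let $n=N=1$. Then \eqref{eq:arrow} implies that
$z:=\bC\widetilde\Sigma^\eps$ has modulus
$r=\sqrt{(\lambda_2-\lambda_3)/(\lambda_1-\lambda_3)}$ and that
$\Omega=(\lambda_1-\lambda_2)z/(1-z)$. Hence
$W=\lambda_3+(\lambda_1-\lambda_2)(1-r^2)/|1-z|^2$ is the usual periodic wave.
\end{remark}

\begin{remark}[Non-abelian phases]
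In case (ii) each characteristic in $\cN^\dn$ has a single partner in
$\cN^\up$. This fails in general. Choose a scalar $u$ such that $u-\lambda$ has
exactly three zeros $q_1<q_2<q_3$, all simple, and take $n=2$ and
\[
U_0=uI+\eta(\chi_1\sigma_1+\chi_2\sigma_2).
\]
Here $\eta>0$ is small, the $\chi_i$ are disjoint narrow bumps equal to $1$
near $q_i$, and the $\sigma_i$ are Hermitian with eigenvalues $\pm1$. Then
$N=2$, and $\Phi$ is a product of functions of $\sigma_1$ and of $\sigma_2$. By
\eqref{eq:Sigma}, the moduli of $\Sigma^\eps_{jk}$ for $j\in\{1,2\}$ and
$k\in\{3,4\}$ are the overlaps of the eigenvectors of $\sigma_1$ with those of
$\sigma_2$. All four are nonzero if $\sigma_1$ and $\sigma_2$ do not commute.
\end{remark}

\begin{remark}[Scope]
We give no rate in \eqref{eq:main}, and we do not treat the caustic set of
non-regular points.
\end{remark}

The paper is organized as follows. In Section~\ref{sec:formula} we adapt the
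explicit formula of \cite{GerardExplicit} to \eqref{eq:sBO}. As in
\cite{BGGM1}, we read it as a first-order differential equation whose unknown
anti-holomorphic right-hand side is fixed by requiring the solution to lie in
the Hardy space. In \cite{BGGM1} that right-hand side has finitely many
parameters because the datum is rational. Here it does not, but we show that it
lies within $O(\eps)$ of a finite-dimensional space. That space is studied in
Section~\ref{sec:limit}, and the approximation is proved in
Section~\ref{sec:estimates}. In Section~\ref{sec:hardy} we turn the Hardy
condition into the relation $a^\up\approx\Sigma^\eps a^\dn$.
Section~\ref{sec:proofs} concludes the proofs, apart from the algebra behind
Proposition~\ref{prop:profile}(c), which is in Appendix~\ref{app:exact}.

We will often use the following fact about Hankel operators. If
$b\in H^\infty$, then for all $k,k'\ge0$
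\begin{equation}\label{eq:hankel}
F\mapsto\Pi^\perp(bF)\quad\text{is compact from $H^{-k}_+$ to $H^{k'}_-$.}
\end{equation}
Indeed, on the Fourier side its kernel is $\widehat b(\xi-\eta)/2\pi$ with
$\xi<0<\eta$, so it is Hilbert-Schmidt between these spaces.

\section{A solution formula for matrix data}\label{sec:formula}

\begin{lemma}\label{lem:formula}
Let $\eps,t>0$, $x\in\R$, and $c\in\C^n$, and put $w:=\Pi U^\eps(t,x)c$. There
is $F\in H^\infty_+$ such that
\begin{equation}\label{eq:ODE}
\ii\eps F'+mF=U_0c-w-g,\qquad g:=\Pi^\perp\big(U_0(c-F)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $U=U^\eps(s,\cdot)$, $U_+=\Pi U$, and $T_bf=\Pi(bf)$. Set
\[
L=\eps D-T_U,\qquad B=\ii T_{|D|U}-\frac\ii\eps T_U^2,\qquad
\mathcal P=B+\frac\ii\eps L^2=\ii\eps D^2-2T_U\partial_y-2T_{\partial_yU_+^*}.
\]
After rescaling, \cite[Theorem 1, Corollary 1, and the proof and remarks that
follow it]{GerardSpin} state that $U\in C(\R;H^k)$ for all $k$, that $\|U\|$ is
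conserved, that $\partial_sL=[B,L]$, and that $\partial_sU_+=\mathcal PU_+$.
Let $\mathcal U(s)$ be the unitary solution of
$\partial_s\mathcal U=B\mathcal U$ with $\mathcal U(0)=\mathrm{Id}$. Then
$\mathcal U(s)\ee^{\ii sL(0)^2/\eps}$ is a unitary propagator for the equation
$\partial_sf=\mathcal Pf$, and it preserves $H^\infty_+$. If $f$ is a solution
of this equation, so is $Lf$. On the Fourier side,
\begin{equation}\label{eq:P}
\widehat{\mathcal Pf}(\xi)=\ii\eps\xi^2\widehat f(\xi)-\frac\ii\pi\int_0^\infty
\min(\xi,\eta)\widehat U(\xi-\eta)\widehat f(\eta)\,\dd\eta,\qquad\xi>0 .
\end{equation}

Let $f(s)$ be the solution with final value given by
\[
\widehat f(t,\xi)=\ii\int_\xi^\infty\ee^{\ii x(\eta-\xi)}\widehat U(t,\eta)c\,\dd\eta,
\qquad\xi>0 .
\]
Then $f(t)\in H^\infty_+$ and $\widehat f(t,0+)=2\pi\ii w$. Moreover
$X^*f(t)=xf(t)+U_+(t)c$, where $X^*$ denotes $\ii\partial_\xi$ on $\xi>0$.

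Let $S_\delta$ be the shift $\widehat f(\xi)\mapsto\widehat f(\xi+\delta)$ on
$\xi>0$. By \eqref{eq:P}, the Fourier transform of $[S_\delta,\mathcal P]f$ is
\[
\ii\eps(2\xi\delta+\delta^2)\widehat f(\xi+\delta)-\frac\ii\pi\int_0^\infty
\min(\delta,\eta)\widehat U(\xi+\delta-\eta)\widehat f(\eta)\,\dd\eta .
\]
Hence $\ii\delta^{-1}[S_\delta,\mathcal P]f\to-2Lf$ in $L^2$ as
$\delta\downarrow0$, uniformly for $0\le s\le t$. Apply Duhamel's formula to
$\ii\delta^{-1}(S_\delta f-f)$ and use that $f$, $Lf$, and $U_+c$ are
solutions. The difference quotients converge at $s=0$, so
$\widehat f(0,\cdot)\in H^1(0,\infty)$, and
\[
X^*f(0)=xf(0)+\Pi U_0c+2tL(0)f(0).
\]
Formula \eqref{eq:P} also shows that
$\partial_s(\ee^{-\ii\eps\xi^2s}\widehat f)=O(\xi)$. Therefore
$\widehat f(0,0+)=2\pi\ii w$, which means that $X^*f(0)=yf(0)+w$. The function
$F=2tf(0)$ thus satisfies $\ii\eps F'-\lambda F+\Pi(U_0F)=\Pi U_0c-w$. This is
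\eqref{eq:ODE}.
\end{proof}

\section{The limiting boundary-value problem}\label{sec:limit}

\subsection{Characteristics}
Where $m(y)$ is invertible, let $E^\pm(y)$ be its positive and negative
spectral projections.

\begin{lemma}\label{lem:local}
For each $t>0$, almost every $x$ is regular. At a regular point the following
hold.
\begin{enumerate}
\item[(a)] $\det m$ has finitely many zeros, and $y_j$ has order
$d_j:=\dim\ker m(y_j)$. The function $m(y)^{-1}-\Gamma_j^{-1}P_j/(y-y_j)$ is
smooth near $y_j$.
\item[(b)] $E^+$ extends smoothly to $y_j$ from either side, with limits
$E_j+P_j^\up$ from the right and $E_j+P_j^\dn$ from the left.
\item[(c)] $\dim\cN^\up=N+n$, and $E_1=P_1^\dn=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X_l(y)=y+2t\mu_l(y)$. By first-order perturbation theory
\cite[Chapter II]{Kato}, the right derivatives at $y$ of those $X_l$ with
$X_l(y)=x$ are the eigenvalues of the form $2tm'(y)$ on $\ker m(y)$. A
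non-regular $x$ is therefore the image under some $X_l$ of a point where
$X_l'$ vanishes or does not exist. Since $X_l$ is Lipschitz, these images form
a null set.

Now let $(t,x)$ be regular. Near a zero $y_j$ of $\det m$, the spectral
projection $P(y)$ of $m(y)$ for the eigenvalues near $0$ is smooth. We have
$m(y)P(y)=(y-y_j)\Gamma(y)$ with $\Gamma$ smooth and $\Gamma(y_j)=\Gamma_j$, so
$\Gamma(y)$ is invertible on $\ran P(y)$. Also, $m(y)$ is negative definite for
$y\ll0$ and positive definite for $y\gg0$. This proves (a) and (b), and (c)
follows by tracking the rank of $E^+$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:profile}(a)}
We enlarge $\cK$ slightly. Let $\cX$ consist of the functions
\[
\varphi=-\lambda c+w+g,\qquad c,w\in\C^n,\quad g\in H^\infty_-,
\]
such that $m^{-1}\varphi-c-\sum_jr_j/(y-y_j)\in L^2_+$, where
$r_j:=\Gamma_j^{-1}P_j\varphi(y_j)$. This difference is always in $L^2$, so the
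condition concerns only its Fourier support. The subspace $c=0$ is $\cK$.

Let $\psi$ be the distribution $m^{-1}\varphi$ with each pole read as
$(y-y_j+\ii0)^{-1}$. For $\varphi\in\cX$ we have $\psi-c\in H^{-1}_+$ and
$m\psi=\varphi$. The negative-frequency part of this equation is
\begin{equation}\label{eq:g}
g=\Pi^\perp(U_0\psi).
\end{equation}

\begin{lemma}\label{lem:identities}
Let $\varphi=w+g\in\cK$. Then $-\lambda\varphi\in\cX$. More precisely,
$-\lambda\varphi\in-\lambda w+\gamma+H^\infty_-$ for some $\gamma\in\C^n$, and
\begin{align}
|a^\up|^2-|a^\dn|^2&=2t|w|^2,\label{eq:id1}\\
\langle\bA a^\up,a^\up\rangle-\langle\bB a^\dn,a^\dn\rangle
&=-4t\operatorname{Re}\langle\gamma,w\rangle.\label{eq:id2}
\end{align}
If $a^\up(\varphi)=0$, then $\varphi=0$.
\end{lemma}

\begin{proof}
Let $k=U_0\psi\in H^{-1}$. Its Fourier transform
$\widehat U_0*\widehat\psi/2\pi$ is continuous and polynomially bounded. Put
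$\kappa=\widehat k(0)/2\pi$. From $m\psi=\varphi$ and \eqref{eq:g},
\[
-\lambda\psi=w-\Pi k,\qquad\varphi=w+\Pi^\perp k .
\]
By \eqref{eq:hankel}, $-\lambda k=U_0w-U_0\Pi k$ has its negative-frequency part
in $H^\infty_-$. Differentiating $\widehat k\,1_{\xi<0}$ gives
$-\lambda g=\gamma+\Pi^\perp(-\lambda k)$ with $\gamma=\kappa/(2\ii t)$. Since
also $-\lambda\psi-w\in H^{-1}_+$, we have $-\lambda\varphi\in\cX$. For
$\rho\to+\infty$, the holomorphic extensions satisfy
\begin{equation}\label{eq:expansions}
\varphi(-\ii\rho)=w+\kappa/\rho+o(1/\rho),\qquad
(-\lambda\psi)(\ii\rho)=w-\kappa/\rho+o(1/\rho).
\end{equation}

Consider $\Theta(y)=\varphi(\bar y)^*\psi(y)$ in the upper half-plane. Its
boundary value $\varphi^*m^{-1}\varphi$ is real. Its residue at $y_j$ is
$s_j=|a_j^\up|^2-|a_j^\dn|^2$. Hence $\Theta-\sum_js_j/(y-y_j)$ is a real-valued
element of $L^2_+$, and so it vanishes. Multiply by $-\lambda$, put
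$y=\ii\rho$, and use \eqref{eq:expansions}:
\[
|w|^2-\frac{4\ii t}{\rho}\operatorname{Re}\langle\gamma,w\rangle
=\frac1{2t}\sum_js_j+\frac\ii\rho\sum_js_j\lambda_j+o(1/\rho).
\]
This proves \eqref{eq:id1} and \eqref{eq:id2}.

If $a^\up=0$, then $a^\dn=0$ by \eqref{eq:id1}, and so $\Theta=0$. Since $m>0$
for $y>y_J$, the function $\varphi$ vanishes on a half-line. It is the boundary
value of a bounded holomorphic function, so $\varphi=0$.
\end{proof}

\begin{lemma}\label{lem:index}
We have $\dim\cK\ge N+n$.
\end{lemma}

\begin{proof}
We remove the zeros of $\det m$ one at a time. Put $m_0=m$ and
$m_j=m_{j-1}Z_j$, where
\[
Z_j(y)=I-O_j+\frac{y+\ii}{y-y_j}O_j
\]
and $O_j$ is the orthogonal projection onto the $d_j$-dimensional space
$\ker m_{j-1}(y_j)$. Each $m_j$ is smooth. With $Z=Z_1\cdots Z_J$, the symbol
$S=2t\,mZ/(y-\ii)$ satisfies
\[
\det S=\frac{(2t)^n\det m}{\prod_j(y-y_j)^{d_j}}\cdot
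\frac{(y+\ii)^{2N+n}}{(y-\ii)^n}.
\]
The first factor is real and has no zeros. Thus $S$ is invertible and $\det S$
has winding number $-(N+n)$. Moreover $(y-\ii)(S-I)$ is bounded together with
all its derivatives, so $S-I\in H^\infty$.

A Toeplitz operator on $L^2_+$ whose matrix symbol is continuous and invertible
on $\R\cup\{\infty\}$ is Fredholm, with index equal to minus the winding number
of the determinant \cite{BS}. Therefore $\dim\ker T_S\ge N+n$.

Let $u\in\ker T_S$. Then $v:=Su=\Pi^\perp((S-I)u)$ is in $H^\infty_-$ by
\eqref{eq:hankel}, and hence $u=S^{-1}v\in H^\infty_+$. Since
$(y-\ii)(S-I)u\in H^\infty$, the function $\varphi:=(y-\ii)v$ lies in
$\C^n+H^\infty_-$. Finally $m^{-1}\varphi=2tZu$, where $Z$ is rational and
bounded at infinity and has only simple poles, located at the $y_j$. Thus
$\varphi\in\cK$, and $u\mapsto\varphi$ is injective.
\end{proof}

The two lemmas show that $a^\up:\cK\to\cN^\up$ is an isomorphism. We write
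$\varphi_\alpha$ for the element of $\cK$ with $a^\up=\alpha$. By
\eqref{eq:id1}, $\bV$ is an isometry between spaces of equal dimension, so it
is unitary. For $\alpha=\bC^*b$ we have $w=0$ and $a^\dn=b$. Then
\eqref{eq:id2} gives $\bC\bA\bC^*=\bB$, which proves \eqref{eq:arrow}. \qed

\begin{lemma}\label{lem:X}
For each $(c,\alpha)\in\C^n\times\cN^\up$ there is a unique $\varphi\in\cX$ with
coefficient $c$ and with $a^\up=\alpha$. There is a matrix $\Omega_0$ with
$\Omega_0+\Omega_0^*=\overline U$ such that this $\varphi$ satisfies
\begin{equation}\label{eq:X}
a^\dn=\bC\alpha+\sqrt{2t}\,\bQ c,\qquad
w=\Omega_0c+\frac{1}{\sqrt{2t}}\bR\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:identities}. By linearity, it suffices
to prove the rest for $\alpha=0$. Put $\beta=\sqrt{2t}\,\bR^*c$, so that
$\varphi_\beta$ has $w=c$ and $a^\dn=0$. The function
$-\lambda\varphi_\beta+\varphi_{\bA\beta}\in\cX$ has coefficient $c$, and it has
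$a^\up=0$ and $a^\dn=\sqrt{2t}\,\bQ c$. Its constant term is
$\Omega_0c:=\gamma(\varphi_\beta)+\overline Uc$. By \eqref{eq:id2},
$\operatorname{Re}\langle\gamma(\varphi_\beta),c\rangle
=-\frac12\langle\overline Uc,c\rangle$. Hence $\Omega_0+\Omega_0^*=\overline U$.
\end{proof}

\subsection{Nonvanishing of the denominator}
The following lemma implies Proposition~\ref{prop:profile}(b). If $J=1$, then
$N=0$ and there is nothing to prove. Otherwise let
$\delta:=\min_j(\lambda_j-\lambda_{j+1})>0$.

\begin{lemma}\label{lem:invertible}
For every causal contraction $\Sigma$, the operator $I-\Sigma\bC$ is
invertible. The norm of its inverse is bounded in terms of
$(\lambda_1-\lambda_J)/\delta$ only.
\end{lemma}

\begin{proof}
By causality, $|1_{\bA\le s+\delta}\Sigma b|\le|1_{\bB\le s}b|$ for all $s\in\R$
and $b\in\cN^\dn$. Square this and integrate over $s<\lambda_1$. With
$\bA_1:=\lambda_1-\bA$ and $\lambda_1-\bB=\bC\bA_1\bC^*$, we obtain
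\begin{equation}\label{eq:causal}
\delta|\Sigma b|^2+\langle\bA_1\Sigma b,\Sigma b\rangle
\le\langle\bA_1\bC^*b,\bC^*b\rangle .
\end{equation}
Given $\alpha$, take $b=\bC\alpha$ and $r=\alpha-\Sigma b$. Then
$\bC^*b=\alpha-\bR^*\bR\alpha$, and
\[
|\bR\alpha|^2=|\alpha|^2-|b|^2\le|\alpha|^2-|\alpha-r|^2\le2|\alpha||r| .
\]
Both $\Sigma b$ and $\bC^*b$ have norm at most $|\alpha|$, so \eqref{eq:causal}
yields
\[
\delta|\alpha-r|^2\le2(\lambda_1-\lambda_J)|\alpha|\big(|r|+\sqrt{2|\alpha||r|}\big).
\]
This bounds $|r|/|\alpha|$ from below as claimed.
\end{proof}

\section{Estimates that are uniform in $\eps$}\label{sec:estimates}

Fix a regular point $(t,x)$ and let $(\tau,\zeta)$ range over a bounded set.
The matrix \eqref{eq:m} associated with $(t+\eps\tau,x+\eps\zeta)$ has the form
$m_\eps=m+\eps\nu$. Here $\nu$ is a real affine function of $y$ with bounded
coefficients. On bounded intervals it has a primitive
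\begin{equation}\label{eq:theta}
\vartheta=\zeta\lambda-\tau\lambda^2+O(\eps).
\end{equation}
Lemma~\ref{lem:formula}, applied at that point, gives $F\in H^\infty_+$ with
\begin{equation}\label{eq:ODE2}
\ii\eps F'+m_\eps F=G:=U_0c-w-g,\qquad g=\Pi^\perp(U_0(c-F)).
\end{equation}
We associate with this solution the quantities
\begin{equation}\label{eq:phi}
\varphi:=-\lambda c+w+g=mc-G,\qquad\nn:=|c|+|w|+\|g\|_{H^6}.
\end{equation}
We do not yet know that $\nn$ is bounded, so every estimate will be linear in
$\nn$. Fix $y_0<y_1$ and $y_{J+1}>y_J$. We call the intervals $(y_j,y_{j+1})$
\emph{gaps}.

\subsection{Oscillatory integrals}
The second part of the next lemma is a version of the adiabatic theorem
\cite{KatoAdiabatic}.

\begin{lemma}\label{lem:osc}
\begin{enumerate}
\item[(a)] For $p,q\in[y_0,y_{J+1}]$ and $\|b\|_{C^1}\le1$, we have
$|\int_p^q\Phi^*b\,\dd y|\lesssim\sqrt\eps$. If $p$ and $q$ stay in compact
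subsets of $[y_0,y_{J+1}]\setminus\{y_1,\dots,y_J\}$ and $(p,q)$ contains $y_j$
and no other zero, then, uniformly in $p,q,b$,
\[
\frac1{\sqrt{2\pi\eps}}\int_p^q\Phi^*b\,\dd y=\Phi(y_j)^*|\Gamma_j|^{-1/2}
\big(\ee^{-\ii\pi/4}P_j^\up+\ee^{\ii\pi/4}P_j^\dn\big)b(y_j)+o(1).
\]
\item[(b)] On each gap, $\Phi^*E^+\Phi$ is constant up to a uniform error
$o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\Phi^*m=\ii\eps(\Phi^*)'$. Also $m^{-1}$ and $(m^{-1})'$ are
$O(d^{-1})$ and $O(d^{-2})$, where $d$ is the distance to the zeros.
Integration by parts shows that the region $d\ge K\sqrt\eps$ contributes
$O(\sqrt\eps/K)$. The choice $K=1$ gives the first claim.

Let $s=y-y_j$ with $|s|\le K\sqrt\eps$. Write $b(y)=P_jb(y_j)+m(y)b_1+O(s)$
with $b_1$ constant. The last two terms contribute $O_K(\eps)$. Next, choose
$Y=(I-P_j)YP_j$ with $m(y_j)Y=-(I-P_j)m'(y_j)P_j$. Then
$m(y)(P_j+sY)=s(P_j+sY)\Gamma_j+O(s^2)$, and consequently
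\[
\frac{\dd}{\dd y}\Big[\Phi^*(P_j+sY)\ee^{\ii\Gamma_js^2/(2\eps)}\Big]
=O(1+s^2/\eps).
\]
Therefore
$\Phi(y)^*P_j=\Phi(y_j)^*\ee^{-\ii\Gamma_js^2/(2\eps)}P_j+O_K(\sqrt\eps)$.
Integrate, let $\eps\to0$ and then $K\to\infty$, and evaluate the Fresnel
integral.

(b) The derivative of $\Phi^*E^+\Phi$ is $\Phi^*(E^+)'\Phi$. It is bounded by
Lemma~\ref{lem:local}(b), so small neighborhoods of the endpoints contribute
little. Inside the gap, $(E^+)'$ is off-diagonal with respect to $E^\pm$, so
$(E^+)'=[m,Y]$ with $Y$ smooth. Then
$\Phi^*(E^+)'\Phi=\ii\eps(\Phi^*Y\Phi)'-\ii\eps\Phi^*Y'\Phi$, whose integral over
subintervals of a fixed compact set is $O(\eps)$.
\end{proof}

\subsection{Strong and weak bounds for $F$}
The function $F$ may be as large as $\eps^{-1/2}$, but it is bounded in a
negative Sobolev space. To see this, choose scalar Schwartz functions $\chi_j$
with Fourier support in $(-\infty,0)$ and with $\chi_j(y_k)=\delta_{jk}$. For a
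$\C^n$-valued Schwartz function $\theta$, put
\[
\theta^\flat:=m^{-1}\Big(\theta-\sum_j\chi_jP_j\theta(y_j)\Big).
\]
By Lemma~\ref{lem:local}(a) and Hardy's inequality, $\theta^\flat$ is a Schwartz
function and
$\|\langle y\rangle\theta^\flat\|_{H^k}\lesssim\|\theta\|_{H^{k+1}}$. Hence
$\langle\mathcal RG,\theta\rangle:=\langle G,\theta^\flat\rangle$ defines a
bounded map $\mathcal R:L^\infty\to H^{-1}$, and $m\mathcal RG=G$. Elements of
$H^{-k}_+$ are orthogonal to the $\chi_j$, so
\begin{equation}\label{eq:flat}
\langle F,\theta\rangle=\langle mF,\theta^\flat\rangle,\qquad F\in H^{-k}_+ .
\end{equation}

\begin{lemma}\label{lem:bounds}
For small $\eps$, the solution of \eqref{eq:ODE2} satisfies
\begin{gather}
|F-m_\eps^{-1}G|\lesssim\eps\nn/\langle y\rangle
\quad\text{for }y\notin(y_0,y_{J+1}),\label{eq:tail}\\
\|F\|_{L^\infty}+\|F\|_{L^2}\lesssim\eps^{-1/2}\nn,\qquad
\|F\|_{H^{-2}}\lesssim\nn,\qquad
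\|F-\mathcal RG\|_{H^{-4}}\lesssim\eps\nn.\label{eq:bounds}
\end{gather}
\end{lemma}

\begin{proof}
Outside $(y_0,y_{J+1})$, the matrix $m_\eps^{-1}$ and its derivatives are
$O(\langle y\rangle^{-1})$. Put $\mathcal Du=-\ii\eps(m_\eps^{-1}u)'$ and
$r=F-m_\eps^{-1}(G+\mathcal DG)$. Then
\[
\ii\eps r'+m_\eps r=\mathcal D^2G=O(\eps^2\langle y\rangle^{-2}\nn).
\]
Since $m_\eps$ is Hermitian, $\big||r|'\big|\lesssim\eps\langle y\rangle^{-2}\nn$.
Integrating from $\pm\infty$, where $r$ vanishes, gives \eqref{eq:tail}.

On $[y_0,y_{J+1}]$ we use
\begin{equation}\label{eq:duhamel}
(\ee^{-\ii\vartheta}\Phi^*F)'=-\frac\ii\eps\Phi^*\ee^{-\ii\vartheta}G .
\end{equation}
Together with Lemma~\ref{lem:osc}(a) and \eqref{eq:tail}, this gives the first
bound in \eqref{eq:bounds}. Finally, \eqref{eq:flat} gives
$\langle F-\mathcal RG,\theta\rangle=-\eps\langle\ii F'+\nu F,\theta^\flat\rangle$,
so
\[
\|F-\mathcal RG\|_{H^{-k-2}}\lesssim\eps\|F\|_{H^{-k}} .
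\]
Take $k=0$ for the second bound, and then $k=2$ for the third.
\end{proof}

\subsection{Reduction to finite dimension}
The next estimate does not involve $\eps$.

\begin{lemma}\label{lem:stability}
Let $c,w\in\C^n$ and $F\in H^{-4}_+$ be arbitrary. Define $g$, $G$, $\varphi$,
and $\nn$ by the formulas in \eqref{eq:ODE2}--\eqref{eq:phi}, without assuming
the differential equation. Then
\[
\nn\lesssim|c|+|a^\up(\varphi)|+\|F-\mathcal RG\|_{H^{-4}} .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence with $\nn=1$ along which the right-hand
side tends to zero. The functions $F$ are bounded in $H^{-4}_+$. By
\eqref{eq:hankel}, along a subsequence $F$ converges weakly and $(w,g)$
converges in $\C^n\times H^6$. The limit satisfies $c=0$, $\nn=1$,
$g\in H^\infty_-$, $a^\up(\varphi)=0$, and $mF=G=-\varphi$.

Let $\psi=m^{-1}\varphi$, with the poles read as $(y-y_j+\ii0)^{-1}$. Then
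$m(F+\psi)=0$. Any test function with $P_j\theta(y_j)=0$ for all $j$ equals
$m\theta^\flat$, so $F+\psi=\sum_jb_j\delta_{y_j}$ for some vectors $b_j$. On
$\xi<0$, the Fourier transforms of $F$ and of the pole terms vanish. There the
transform of the $L^2$ part of $\psi$ equals $\sum_jb_j\ee^{-\ii\xi y_j}$. This
forces all $b_j=0$, and so $\varphi\in\cK$. Lemma~\ref{lem:identities} now gives
$\varphi=0$, which contradicts $\nn=1$.
\end{proof}

\begin{proposition}\label{prop:reduction}
For the solution of \eqref{eq:ODE2} and small $\eps$, we have
$\nn\lesssim|c|+|a^\up|$ and
\[
a^\dn=\bC a^\up+\sqrt{2t}\,\bQ c+O(\eps\nn),\qquad
w=\Omega_0c+\frac1{\sqrt{2t}}\bR a^\up+O(\eps\nn).
\]
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{lem:stability} and \eqref{eq:bounds}.
Let $\varphi_*\in\cX$ have the same $c$ and $a^\up$ as $\varphi$, and put
$F_*=c-\psi_*$. By \eqref{eq:g} and \eqref{eq:flat}, the triple $(c,w_*,F_*)$ is
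as in Lemma~\ref{lem:stability}, with $F_*=\mathcal RG_*$. Applying that lemma to
the difference of the two triples gives
$|w-w_*|+\|g-g_*\|_{H^6}\lesssim\eps\nn$. Now use \eqref{eq:X}.
\end{proof}

\section{Consequences of the Hardy condition}\label{sec:hardy}

We first describe the idea. A homogeneous solution of \eqref{eq:ODE2}
oscillates with local frequencies equal to the eigenvalues of $m/\eps$. At each
$y_j$ the source $G$ emits a wave of size $\eps^{-1/2}$, in proportion to
$P_j\varphi(y_j)$. Since $F\in L^2_+$, no wave can have negative frequency and
no wave can escape to infinity. Whatever is emitted where an eigenvalue of $m$
becomes positive must therefore be cancelled where an eigenvalue becomes
negative. This balance is the relation $a^\up\approx\Sigma^\eps a^\dn$.

\begin{lemma}[No waves of negative frequency]\label{lem:negative}
For $1\le j<J$, fix a compact interval of positive length in $(y_j,y_{j+1})$.
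It contains a point $p_j$, depending on $F$, at which
\begin{equation}\label{eq:negative}
|E^-(F-m^{-1}G)|\lesssim\sqrt\eps\,\nn .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff supported in the gap and equal to $1$ on the interval.
Put $u=\chi E^-(F-m^{-1}G)$. By \eqref{eq:ODE2} and \eqref{eq:bounds},
$\eps Du=mu+r$ with $\|r\|_{L^2}\lesssim\sqrt\eps\,\nn$. By \eqref{eq:hankel} and
the $H^{-2}$ bound, $\|\Pi^\perp u\|_{H^1}\lesssim\nn$. Hence, for some
$C_0,c_0>0$,
\[
-C_0\eps\nn^2\le\langle\eps Du,u\rangle
\le-c_0\|u\|_{L^2}^2+C_0\sqrt\eps\,\nn\|u\|_{L^2}.
\]
Thus $\|u\|_{L^2}\lesssim\sqrt\eps\,\nn$, and the claim follows.
\end{proof}

We also set $p_0=y_0$ and $p_J=y_{J+1}$. At these two points \eqref{eq:tail}
applies.

\begin{proposition}[General data]\label{prop:connection}
The map $\Sigma^\eps$ is a causal contraction, and
$(\Sigma^\eps)^*\Sigma^\eps\to I$. Moreover
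\[
a^\up=\Sigma^\eps_{\tau,\zeta}\,a^\dn+o(1)\nn .
\]
\end{proposition}

\begin{proof}
For $b\in\cN^\dn$, the vector $\alpha=\Sigma^\eps b$ is computed by the backward
recursion $\alpha_J=\beta_J=0$ and
\begin{equation}\label{eq:recursion}
\alpha_j=P_j^\up T_j(\beta_{j+1}-\ii b_{j+1}),\qquad
\beta_j=E_jT_j(\beta_{j+1}-\ii b_{j+1}).
\end{equation}
Therefore $|\alpha_j|^2+|\beta_j|^2\le|\beta_{j+1}|^2+|b_{j+1}|^2$. By
Lemmas~\ref{lem:local}(b) and~\ref{lem:osc}(b),
\[
T_j(E_{j+1}+P_{j+1}^\dn)=(E_j+P_j^\up)T_j+o(1),
\]
so equality holds up to $o(1)|b|^2$. Summing over $j$ and using
$E_1=P_1^\dn=0$ proves the first two claims.

For the last claim, normalize $\nn=1$ and put
\[
u_j=\sqrt{\frac{\eps}{2\pi}}\;\ee^{-\ii\pi/4}\ee^{-\ii\vartheta(p_j)}
\Phi(p_j)^*F(p_j),\qquad
\tilde a_j^{\up,\dn}=\ee^{-\ii\vartheta(y_j)}a_j^{\up,\dn}.
\]
These vectors are bounded, and $u_0,u_J=o(1)$ by \eqref{eq:tail}. Note that
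$P_jG(y_j)=-P_j\varphi(y_j)$. Hence \eqref{eq:duhamel} and
Lemma~\ref{lem:osc}(a) give
\[
\Phi(y_j)(u_j-u_{j-1})=\tilde a_j^\up+\ii\tilde a_j^\dn+o(1).
\]
By Lemmas~\ref{lem:negative}, \ref{lem:osc}(b), and~\ref{lem:local}(b), the
vector $\Phi(y_j)u_j$ is within $o(1)$ of $\ran(E_j+P_j^\up)$. Likewise
$\Phi(y_j)u_{j-1}$ is within $o(1)$ of $\ran(E_j+P_j^\dn)$. With
$\beta_j:=E_j\Phi(y_j)u_j$, it follows that
\[
\Phi(y_j)u_j=\beta_j+\tilde a_j^\up+o(1),\qquad
\Phi(y_j)u_{j-1}=\beta_j-\ii\tilde a_j^\dn+o(1).
\]
Thus $\beta_J$ and $\tilde a_J^\up$ are $o(1)$, and
\[
\beta_j+\tilde a_j^\up=T_j(\beta_{j+1}-\ii\tilde a^\dn_{j+1})+o(1).
\]
This is \eqref{eq:recursion} up to $o(1)$. Therefore
$\tilde a^\up=\Sigma^\eps\tilde a^\dn+o(1)$, and \eqref{eq:theta} finishes the
proof.
\end{proof}

\begin{proposition}[Simple eigenvalues]\label{prop:simple}
Under the hypothesis of Theorem~\ref{thm:main}(ii), and for $\tau=\zeta=0$, we
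have $a^\up=\widetilde\Sigma^\eps a^\dn+O(\eps\nn)$.
\end{proposition}

\begin{proof}
Normalize $\nn=1$. Take $y_0$ and $y_{J+1}$ so close to $y_1$ and $y_J$ that the
eigenvalues are simple on $[y_0,y_{J+1}]$. Fix $l$, and write $e=e_l$ and
$h'=\mu_l-\lambda$. Since $e'\perp e$, there is a smooth $e^{(1)}$ with
$(m-h')e^{(1)}=-\ii e'$. Then $\tilde e=e+\eps e^{(1)}$ satisfies
$\ii\eps\tilde e'+(m-h')\tilde e=O(\eps^2)$. By \eqref{eq:bounds}, the scalar
function $f=\tilde e^*F$ obeys
\[
\ii\eps f'+h'f=\tilde e^*G+O(\eps^{3/2}).
\]
Integrate this between two of the points $p_0,\dots,p_J$, say $p<q$. The
scalar stationary phase formula, with its endpoint terms, gives
\[
\Big[\ee^{-\ii h/\eps}\Big(f-\frac{e^*G}{h'}\Big)\Big]_p^q
=-\ii\sqrt{\frac{2\pi}\eps}\sum_{\substack{p<y_j<q\\h'(y_j)=0}}
\ee^{-\ii h(y_j)/\eps}\,\ee^{-\frac{\ii\pi}4\operatorname{sgn}h''(y_j)}
\frac{e(y_j)^*G(y_j)}{|h''(y_j)|^{1/2}}+O(\sqrt\eps).
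\]
Here $h''(y_j)=\Gamma_j$. By \eqref{eq:negative}, \eqref{eq:tail}, and
\eqref{eq:bounds}, the expression in brackets is $O(\sqrt\eps)$ at each $p_i$
where $h'<0$, and also at $p_J$.

If $y_j<y_k$ are consecutive zeros of $h'$ with $h'>0$ between them, take
$p=p_{j-1}$ and $q=p_k$. We obtain
\[
\ee^{-\ii h(y_j)/\eps}e(y_j)^*a_j^\up
+\ii\,\ee^{-\ii h(y_k)/\eps}e(y_k)^*a_k^\dn=O(\eps).
\]
If $y_j$ is the last zero of $h'$, take $p=p_{j-1}$ and $q=p_J$. We obtain
$a_j^\up=O(\eps)$. As $l$ varies, these are all the components of the claimed
relation.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
In case (i), let $\Sigma=\Sigma^\eps_{\tau,\zeta}$. In case (ii), let
$\Sigma=\widetilde\Sigma^\eps$. The latter is a causal isometry, because each
zero at which $\mu_l-\lambda$ decreases has its own preceding zero at which it
increases. By Section~\ref{sec:hardy}, $a^\up=\Sigma a^\dn+O(\eta\nn)$, with
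$\eta=o(1)$ in case (i) and $\eta=\eps$ in case (ii). Combining this with
Proposition~\ref{prop:reduction},
\[
(I-\Sigma\bC)a^\up=\sqrt{2t}\,\Sigma\bQ c+O((\eps+\eta)\nn).
\]
By Lemma~\ref{lem:invertible},
$\nn\lesssim|c|+|a^\up|\lesssim|c|+(\eps+\eta)\nn$. Hence $\nn\lesssim|c|$ for
small $\eps$. Solving for $a^\up$ and using Proposition~\ref{prop:reduction}
again, we get $w=\Omega_0c+\Omega(\Sigma)c+O(\eps+\eta)|c|$. Since $c$ is
arbitrary,
\[
\Pi U^\eps(t+\eps\tau,x+\eps\zeta)=\Omega_0+\Omega(\Sigma)+O(\eps+\eta).
\]
Adding the adjoint and using $\Omega_0+\Omega_0^*=\overline U$ gives both
asymptotic formulas.

It remains to justify the uniformity in (ii). The zeros of each
$\mu_l-\lambda$ are simple. So in a small compact neighborhood of $(t,x)$ every
point is regular and satisfies the hypothesis of (ii), and $y_j$, $P_j$,
$\Gamma_j$ vary smoothly. The $\chi_j$ can be chosen to vary smoothly as well.
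The constants in Lemmas~\ref{lem:invertible}, \ref{lem:bounds},
and~\ref{lem:negative} and in Proposition~\ref{prop:simple} are then uniform. In
the proof of Lemma~\ref{lem:stability}, let the point vary along the sequence
and pass to a convergent subsequence. The limit is again a nonzero element of
$\cK$ with $a^\up=0$, now at the limiting point, so that constant is uniform
too. \qed

\subsection{Proof of Corollary~\ref{cor:weak}}
Let $x$ be regular and let $\Sigma$ be a causal contraction. If $N\ge1$, each
block of $\ee^{-\ii\delta\zeta}\Sigma_{0,\zeta}$ is bounded and holomorphic for
$\operatorname{Im}\zeta>0$. The maximum principle gives
$\|\Sigma_{0,\zeta}\|\le\ee^{-\delta\operatorname{Im}\zeta}$. By
Lemma~\ref{lem:invertible}, $\Omega(\Sigma_{0,\zeta})$ is holomorphic in the
upper half-plane and
\begin{equation}\label{eq:decay}
|\Omega(\Sigma_{0,\zeta})|\lesssim\ee^{-\delta\operatorname{Im}\zeta}.
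\end{equation}
Cauchy's theorem then bounds $\int_0^\ell\Omega(\Sigma_{0,\zeta})\,\dd\zeta$
uniformly in $\ell$ and $\Sigma$. If $N=0$, then $\Omega=0$. Thus, by
\eqref{eq:main}, the averages
$U^\eps_\ell(x)=\ell^{-1}\int_0^\ell U^\eps(t,x+\eps\zeta)\,\dd\zeta$ satisfy
\[
\limsup_{\eps\to0}|U^\eps_\ell(x)-\overline U(t,x)|\le C(x)/\ell
\quad\text{for almost every }x .
\]
The family $U^\eps(t,\cdot)$ is bounded in $L^2$. Let $V$ be its weak limit
along some sequence $\eps\to0$. For fixed $\ell$, the averages $U_\ell^\eps$
also converge weakly to $V$. By Mazur's lemma, convex combinations of tails of
this sequence converge to $V$ almost everywhere. Hence
$|V-\overline U|\le C(x)/\ell$ almost everywhere for every integer $\ell$, and
so $V=\overline U$.

Next, recall that $X_l(y)=y+2t\mu_l(y)$. For almost every $x$,
\[
\tr\bA^2-\tr\bB^2=\sum_l\sum_{X_l(y)=x}\mu_l(y)^2\operatorname{sgn}X_l'(y).
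\]
By the area formula, the integral of this expression over $x$ is
$\sum_l\int\mu_l^2(1+2t\mu_l')\,\dd y=\|U_0\|^2$. On the other hand,
\eqref{eq:arrow} gives
$\tr\bA^2-\tr\bB^2=\tr\overline U^2+2\tr(\bQ^*\bQ)$. This proves
\eqref{eq:defect}. Since $\|U^\eps(t,\cdot)\|=\|U_0\|$, the convergence is strong
if and only if $\bQ=0$ almost everywhere.

We claim that $\bQ=0$ if and only if $N=0$. Suppose that $N\ge1$ and $\bQ=0$.
By \eqref{eq:arrow}, $\ker\bR$ is a nonzero $\bA$-invariant subspace, so it
contains some $\alpha\ne0$ with $\bA\alpha=\lambda_j\alpha$. By
Lemma~\ref{lem:identities}, $(\lambda-\lambda_j)\varphi_\alpha$ lies in $\cK$. It
has $a^\up=0$, so it vanishes, which is absurd. The converse is trivial.
Finally, by the area formula, $N=0$ for almost every $x$ if and only if
$X_l'\ge0$ almost everywhere for all $l$. \qed

\appendix
\section{The profiles are exact solutions}\label{app:exact}

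We prove Proposition~\ref{prop:profile}(c). Write $\Sigma$ for
$\Sigma_{\tau,\zeta}$, and let a prime denote $\partial_\zeta$. Put
$X=\Sigma(I-\bC\Sigma)^{-1}$, so that $\Omega=\bR X\bQ$.

Replacing the numbers $\zeta\lambda_j-\tau\lambda_j^2$ by arbitrary angles
preserves causal isometries. Hence $\Omega$ is the restriction to a linear flow
of a smooth function on the torus $\mathbb T^J$. By \eqref{eq:decay}, its
frequencies in $\zeta$ are positive, so $|D|W=-\ii\Omega'+\ii\Omega'^*$. With
this substitution, \eqref{eq:sBO} with $\eps=1$ becomes
\begin{equation}\label{eq:goal}
\partial_\tau W+\ii\Omega''-\ii\Omega''^*+2W\Omega'+2\Omega'^*W=0 .
\end{equation}

From \eqref{eq:arrow} and $\bC^*\bC+\bR^*\bR=I$, we have
\[
\bC\bA-\bB\bC=M:=\bQ\bR,\qquad\bQ^*\bC=\bR\bA-\overline U\bR .
\]
We also have $X=(I+X\bC)\Sigma=\Sigma(I+\bC X)$ and
$\dd X=(I+X\bC)\,\dd\Sigma\,(I+\bC X)$. It follows that
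\begin{align*}
X'&=\ii(\bA X-X\bB+XMX),\\
\partial_\tau X&=-\ii(\bA^2X-X\bB^2+XM\bA X+X\bB MX).
\end{align*}
Differentiating the first identity and then substituting it into the result,
\[
\ii X''+2(\bA+XM)X'=(\bA+XM)X'+X'(\bB-MX)=-\partial_\tau X .
\]
Multiply by $\bR$ on the left and by $\bQ$ on the right. With
$H:=\bQ^*\bC X\bQ$, this gives
\begin{equation}\label{eq:half}
\partial_\tau\Omega+\ii\Omega''+2(\overline U+\Omega)\Omega'+2H'=0 .
\end{equation}
Since $\Sigma$ is an isometry, $X^*X=(I+\bC X)^*(I+\bC X)$. Equivalently,
$X^*\bR^*\bR X=I+\bC X+X^*\bC^*$, and therefore
$\Omega^*\Omega=\bQ^*\bQ+H+H^*$. Adding \eqref{eq:half} to its adjoint and
using $(H+H^*)'=\Omega^*\Omega'+\Omega'^*\Omega$ gives \eqref{eq:goal}. \qed

\begin{thebibliography}{99}
\bibitem{BLL} B.~K. Berntson, E.~Langmann, and J.~Lenells, \emph{Spin
generalizations of the Benjamin-Ono equation}, Lett. Math. Phys. 112 (2022);
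arXiv:2201.07269.
\bibitem{BGGM1} E.~Blackstone, L.~Gassot, P.~G\'erard, and P.~D. Miller,
\emph{The Benjamin-Ono initial-value problem for rational data with application
to long-time asymptotics and scattering}, arXiv:2410.14870.
\bibitem{BGGM2} E.~Blackstone, L.~Gassot, P.~G\'erard, and P.~D. Miller,
\emph{The Benjamin-Ono equation in the zero-dispersion limit for rational
initial data: generation of dispersive shock waves}, arXiv:2410.17405.
\bibitem{BS} A.~B\"ottcher and B.~Silbermann, \emph{Analysis of Toeplitz
Operators}, 2nd ed., Springer, 2006.
\bibitem{DVZ} P.~Deift, S.~Venakides, and X.~Zhou, \emph{New results in small
dispersion KdV by an extension of the steepest descent method for
Riemann-Hilbert problems}, Int. Math. Res. Not. (1997), no.~6, 285--299.
\bibitem{DK} S.~Yu. Dobrokhotov and I.~M. Krichever, \emph{Multi-phase
solutions of the Benjamin-Ono equation and their averaging}, Math. Notes 49
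(1991), 583--594.
\bibitem{GGM} L.~Gassot, P.~G\'erard, and P.~D. Miller, \emph{An explicit
formula for the solution of the Benjamin-Ono equation and its applications},
arXiv:2610.00770.
\bibitem{GerardSpin} P.~G\'erard, \emph{The Lax pair structure for the spin
Benjamin-Ono equation}, Adv. Contin. Discrete Models (2023); arXiv:2202.08219.
\bibitem{GerardExplicit} P.~G\'erard, \emph{An explicit formula for the
Benjamin-Ono equation}, Tunis. J. Math. 5 (2023), 593--603.
\bibitem{GerardZero} P.~G\'erard, \emph{The zero dispersion limit for the
Benjamin-Ono equation on the line}, C. R. Math. 362 (2024), 619--634.
\bibitem{GerardHe} P.~G\'erard and J.~He, \emph{An explicit formula for the
Benjamin-Ono hierarchy with applications to traveling waves and zero-dispersion
limits}, arXiv:2604.20464.
\bibitem{GerardLenzmann} P.~G\'erard and E.~Lenzmann, \emph{A Lax pair
structure for the half-wave maps equation}, Lett. Math. Phys. 108 (2018);
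arXiv:1707.05028.
\bibitem{KatoAdiabatic} T.~Kato, \emph{On the adiabatic theorem of quantum
mechanics}, J. Phys. Soc. Japan 5 (1950), 435--439.
\bibitem{Kato} T.~Kato, \emph{Perturbation Theory for Linear Operators}, 2nd
ed., Springer, 1976.
\bibitem{LL} P.~D. Lax and C.~D. Levermore, \emph{The small dispersion limit of
the Korteweg-de Vries equation I--III}, Comm. Pure Appl. Math. 36 (1983).
\bibitem{Miller} P.~D. Miller, \emph{On the generation of dispersive shock
waves}, Phys. D 333 (2016); arXiv:1510.03686.
\bibitem{MX} P.~D. Miller and Z.~Xu, \emph{On the zero-dispersion limit of the
Benjamin-Ono Cauchy problem for positive initial data}, Comm. Pure Appl. Math.
64 (2011), 205--270.
\end{thebibliography}
\end{document}
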